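# A Nearly Tight Erdős–Pósa Function for Large Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of treewidth at least $c\,kr\log^c(kr+1)$ contains $k$ vertex-disjoint subgraphs of treewidth at least $r$, where $c$ is an absolute constant. This confirms a conjecture of Chekuri and Chuzhoy [STOC 2013], who obtained the same conclusion with $kr^2$ or $k^3r$ in place of $kr$. The bound is optimal in both parameters, up to the polylogarithmic factor. It yields an Erdős–Pósa theorem with the same dependence on $k$ and $r$. It also shows that the treewidth needed to force a planar minor is subadditive over its components, up to a polylogarithmic factor.

## 1. Introduction

Erdős and Pósa [9] showed that the cycles of a graph without $k$ disjoint cycles can all be met by $O(k\log k)$ vertices. Robertson and Seymour [23] extended this duality to models of any planar graph. Their argument, and many later ones, have the same shape. A graph of small treewidth is handled with separators. A graph of large treewidth is split into $k$ pieces, each of treewidth large enough to contain one of the desired objects.

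The strength of this method is governed by one function. Let $F(k,r)$ be the least integer such that every graph of treewidth at least $F(k,r)$ has $k$ vertex-disjoint subgraphs of treewidth at least $r$. Chekuri and Chuzhoy [3] proved that
$$F(k,r)\le \min\{kr^2,\,k^3r\}\cdot\operatorname{polylog}(kr),$$
and conjectured that the minimum can be replaced by $kr$ [3, Conjecture 1]. Cames van Batenburg, Huynh, Joret, and Raymond [2] settled the case of fixed $r$. Their tight Erdős–Pósa theorem for planar minors gives $F(k,r)\le s(r)\,k\log(k+1)$, with a function $s$ for which their proof provides no computable bound. We prove the conjecture for all $k$ and $r$.

**Theorem 1.1 (Main theorem).** *There is a constant $c$ such that, for all integers $k,r\ge1$, every graph of treewidth at least $c\,kr\log^c(kr+1)$ has $k$ vertex-disjoint subgraphs, each of treewidth at least $r$.*

The complete graph on $k(r+1)-1$ vertices shows that the factor $kr$ is needed. Expanders of logarithmic girth show that a logarithmic factor is needed already for $r=2$.

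Theorem 1.1 cannot be reached by first finding a grid minor. A planar graph of treewidth $r$ has $\Omega(r^2)$ vertices, so the grid would need $\Omega(kr^2)$ vertices, and forcing such a grid requires treewidth $\Omega(kr^2)$. This obstacle is independent of further progress on the Grid Minor Theorem [5, 8, 12].

The exponent $c$ given by our proof is large. For fixed $r$ the bound of [2] therefore remains sharper, and we leave open whether $F(k,r)=O(kr\log(k+1))$. Like the conjecture, our theorem is an existence statement. We do not give an algorithm that finds the subgraphs.

Several of our tools have a history. Contracting well-linked sets of small boundary goes back to Räcke [20] and Chuzhoy [6]. Partitioning the contracted graph at random, and controlling it by a potential function, are ideas from [3, 5, 6]. We also use the cut-matching game of Khandekar, Rao, and Vazirani [16], with the entropy analysis of [15]. The main new step is a way of choosing a single scale at which paths travel in bundles, without paying for each scale that is rejected.

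## 2. Consequences of our results

The corollaries below are proved in Section 10. In each of them, $c$ is an absolute constant.

### Erdős–Pósa functions

For a class $\mathcal F$ of graphs, let $\nu_{\mathcal F}(G)$ be the largest number of vertex-disjoint subgraphs of $G$ that belong to $\mathcal F$. Let $\tau_{\mathcal F}(G)$ be the least number of vertices meeting all subgraphs of $G$ in $\mathcal F$.

**Corollary 2.1.** *Let $r\ge1$, and let $\mathcal F$ be a class of connected graphs such that every graph of treewidth at least $r$ has a subgraph in $\mathcal F$. If $\nu_{\mathcal F}(G)=k$, then $\tau_{\mathcal F}(G)\le c\,kr\log^c(kr+1)$.*

In particular, a graph either has $k$ disjoint subgraphs of treewidth at least $r$, or its treewidth can be brought below $r$ by deleting $kr\operatorname{polylog}(kr)$ vertices. Disjoint copies of $K_{2r+1}$ show that this is tight up to the polylogarithmic factor.

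For a planar graph $H$, let $g(H)$ be the least positive integer such that treewidth at least $g(H)$ forces an $H$ minor. For connected $H$, Corollary 2.1 gives the Erdős–Pósa function $k\,g(H)\operatorname{polylog}(k\,g(H))$ for $H$-models. The corresponding bound from [3] has $g(H)^2$ in place of $g(H)$.

### Excluding a disconnected planar graph

**Corollary 2.2.** *Let $r_1,\dots,r_k$ be positive integers with sum $S$. Every graph of treewidth at least $cS\log^c(S+1)$ has vertex-disjoint subgraphs $G_1,\dots,G_k$ with $\operatorname{tw}(G_i)\ge r_i$. Hence a planar graph $H$ with components $H_1,\dots,H_k$ satisfies $g(H)\le cS\log^c(S+1)$, where $S=\sum_i g(H_i)$.*

For example, $g$ is linear for apex-forests [18] and for wheels [21], so it is near-linear for all disjoint unions of such graphs. Disjoint unions of cycles have been studied in [11, 13, 14].

### Computing minor-closed parameters

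The next statement replaces $p^2k$ by $pk$ in [3, Theorem 5.3].

**Corollary 2.3.** *Let $\pi$ be a minor-monotone graph parameter with values in $\mathbb N$ that is superadditive over components and positive on graphs of treewidth at least $p$. Suppose that $\pi(G)$ can be computed in time $f(w)|G|^{O(1)}$ from a tree-decomposition of width at most $w$. Then, for $k\ge1$, one can decide whether $\pi(G)\le k$ in time $(2^{O(t)}+f(O(t)))|G|^{O(1)}$, where $t=pk\log^c(pk+1)$.*

## 3. Overview of the proof

Logarithms are binary, and $|G|$ is the number of vertices of $G$. A *terminal* of a subgraph $C$ is an edge with exactly one end in $C$. We sometimes create terminals by attaching dangling edges. For a set $T$ of terminals, $T(X)$ counts those with an end in $X$. We call $T$ *$\alpha$-linked* in $C$ if every partition $(X,Y)$ of $V(C)$ is crossed by at least $\alpha\min\{T(X),T(Y)\}$ edges of $C$. This property passes to subsets of $T$.

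A *clique-of-sets* of order $N$ and width $W$ consists of disjoint subgraphs $S_1,\dots,S_N$, called *nodes*, and a set $E_{ij}$ of $W$ edges between every two nodes $S_i,S_j$, such that $\bigcup_jE_{ij}$ is $1$-linked in $S_i$ for each $i$. This is a variant of the path-of-sets systems of [5].

**Theorem 3.1 (Main technical theorem).** *There is a constant $c$ such that the following holds for all sufficiently large $n$. If a subcubic graph with at most $n$ vertices contains a clique-of-sets of order at least $\log^c n$ and width $W$, then for every $r\ge1$ it has $\lfloor W/(r\log^c n)\rfloor$ vertex-disjoint subgraphs of treewidth at least $r$.*

To see the difficulty, suppose that we have disjoint well-linked pieces with about $s\le r$ terminals each, joined by disjoint paths. If these paths run in bundles of nearly $s$, the graph of pieces has small degree. If that graph also expands, we can pack expanders of order about $r/s$ in it as minors. Each of them lifts to a subgraph of treewidth about $r$.

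The paths leaving a piece may instead scatter among many other pieces. Scattering is also useful, because a random colouring of the pieces then produces several disjoint networks, which can be used to connect smaller pieces. However, the paths between the smaller pieces may scatter again. Repeating the argument would lose a polylogarithmic factor at each of many scales.

We avoid the repetition by building pieces at all scales along the same paths. We then select the largest scale $s$ at which substantial scattering is impossible. Two facts make this choice work.

- The threshold for substantial scattering increases slightly with the scale. Every larger scale therefore has paths that scatter at that scale but stay bundled at scale $s$.
- Weak scattering in many disjoint places can be combined into substantial scattering. We may therefore assume that scattering at scale $s$ is negligible where the different parts of the construction are joined.

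We put the larger scales in series and colour them once. This gives enough disjoint networks for a cut-matching game, and almost all the resulting paths run in bundles at scale $s$.

Section 4 collects standard tools. Section 5 proves a decomposition lemma, which is used in Section 6 to deduce Theorem 1.1 from Theorem 3.1. Section 7 builds the pieces, Section 8 selects the scale, and Section 9 proves Theorem 3.1.

## 4. Preliminaries

In Sections 4–9, $G$ is a subcubic graph with at most $n$ vertices, $n$ exceeds a suitable absolute constant, and $L:=\lceil10\log n\rceil$. A quantity is *moderate* if it is at most $L^{O(1)}$, with an absolute exponent.

A *linkage* from an edge set $I$ to an edge set $O$ is a family of paths with first edge in $I$ and last edge in $O$, no two of which share an edge or an internal vertex. The end vertices of these paths play no role. Since $G$ is subcubic, edge-disjoint paths never share an internal vertex.

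In a weighted graph, edges and terminals are counted with their weights. The *congestion* of a flow is the largest ratio of flow to weight on an edge.

**Lemma 4.1.** *Let $0<\alpha\le1$, and let $T$ be a set of terminals of a subgraph $C$.*

1. *$T$ is $\alpha$-linked if and only if all supplies on $T$ that lie in $[-1,1]$ and sum to zero can be realised by a flow in $C$ of congestion at most $1/\alpha$. The same holds in weighted graphs, with supplies bounded by the weights.*
2. *If $T\subseteq E(G)$ is $\alpha$-linked and $I,O\subseteq T$ are disjoint sets of size at least $x$, then there is a linkage of at least $\alpha x$ paths from $I$ to $O$ through $C$.*
3. *If $T$ is $\alpha$-linked and no vertex carries more than four terminals, then $\operatorname{tw}(C)\ge\alpha|T|/36-1$.*

*Proof.* Part 1 is the max-flow min-cut theorem. For part 2, an edge cut between $I$ and $O$ that contains $a$ terminals contains at least $\alpha(x-a)$ edges of $C$, so Menger's theorem applies.

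For part 3, keep one terminal at each vertex that has one. This leaves $t\ge|T|/4$ terminals, and we may assume $t\ge2$. Some set $S$ of at most $\operatorname{tw}(C)+1$ vertices leaves at most $t/2$ of them in each component of $C-S$. Divide these components and the vertices of $S$ into two classes with at least $t/3$ terminals each. Then $3|S|\ge\alpha t/3$. ∎

**Theorem 4.2** (Reed [22]; see [3, Section 2]). *A graph of treewidth $t$ has a set of at least $t/4$ vertices such that attaching one terminal to each of them gives a $1$-linked set.*

**Theorem 4.3** (Chekuri and Chuzhoy [4]). *A graph of treewidth $t\ge2$ has a subcubic minor with $O(t^4)$ vertices and treewidth $\Omega(t/\operatorname{polylog}t)$.*

The *volume* of a vertex set is the sum of its degrees. A graph has *conductance* at least $\phi$ if every cut has weight at least $\phi$ times the smaller of the volumes of its two sides.

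**Theorem 4.4** (Chuzhoy and Nimavat [7]; a stronger bound of Krivelevich and Nenadov appears in [17]). *For some constant $c$ and all $0<\phi<1$, a connected graph with $m\ge2$ vertices, conductance at least $\phi$, and maximum degree at most $d$ contains as a minor every graph $H$ with $|V(H)|+|E(H)|\le\phi^3m/(cd^5\log^2m)$.*

**Lemma 4.5.** *Consider a graph with positive integer edge weights of total $m\le2^{L-1}$. Repeatedly delete a cut of conductance less than $\phi$ from a component. These cuts have total weight at most $2\phi mL$, even if other deletions are interleaved.*

*Proof.* Charge each cut to the edge ends on its side of smaller volume. Whenever an end is charged, the volume of its component is at least halved. ∎

We use Cheeger's inequality, Chernoff's bound, and two further standard estimates.

- *Matrix Chernoff bound* [25]. Consider independent positive semidefinite $d\times d$ matrices of norm at most $\xi$, whose expected sum has least eigenvalue at least $m$. Their sum has least eigenvalue at least $m/2$, except with probability at most $de^{-m/(8\xi)}$.
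- *Bounded differences* [19]. If changing the $i$th of several independent variables changes $Z$ by at most $c_i$, then $\Pr(|Z-\mathbb EZ|>x)\le2\exp(-2x^2/\sum c_i^2)$.

Put $\gamma:=2^{-8}$, and let $q$ be the least power of two with $q\ge L/\gamma$. The following form of the cut-matching game is adapted from [15].

**Lemma 4.6.** *Let $1\le|V|\le2^L$. Let $M_1,\dots,M_t$ be matchings on $V$, and let $\Pi_1,\dots,\Pi_t$ be partitions of $V$. Suppose that each $M_i$ has at least $|V|/32$ edges, all crossing $\Pi_i$. Suppose also that at most $\gamma|V|$ edges of $M_1,\dots,M_{i-1}$, counted with multiplicity, cross $\Pi_i$. Then $t<q$.*

*Proof.* Give each $x\in V$ a probability distribution $p_x$, initially concentrated on $x$. In round $i$, for each $xy\in M_i$, replace both $p_x$ and $p_y$ by their average. The sum of the entropies never decreases, and it is at most $|V|\ln|V|$.

Fix $i$, and consider the sum over $x$ of the mass of $p_x$ outside the part of $\Pi_i$ containing $x$. Averaging within a part preserves this sum. Averaging across parts increases it by at most $1$. Before round $i$, therefore, all but $4\gamma|V|$ vertices have mass at least $3/4$ in their own part.

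It follows that at least $4\gamma|V|$ edges of $M_i$ join distributions at total variation distance at least $1/2$. By Pinsker's inequality, each such edge increases the entropy sum by at least $1/4$. Thus $t\le\gamma^{-1}\ln|V|<q$. ∎

## 5. Mosaics

In this section $J$ is a graph with dangling terminals. Its edges and terminals have positive integer weights of total at most $2^{L-5}$. The *boundary* of $X\subseteq V(J)$ consists of the edges and terminals with exactly one end in $X$, and $\partial X$ is its weight. For a partition $\mathcal C$ of $V(J)$, put $\operatorname{vol}\mathcal C:=\sum_{C\in\mathcal C}\partial C$.

Fix $0<\delta\le1$ and $0<\varepsilon\le\delta/(16L)$. A *tile* is a set $C$ whose boundary is $\varepsilon/4$-linked in $J[C]$. A *mosaic* is a family of disjoint tiles together with a nonempty set of edges between them, called *links*, such that the weighted graph formed by the links on the tiles has these properties:

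- it is bipartite and has conductance at least $1/(64L)$;
- every tile $C$ has degree $d_C\ge\delta\,\partial C/32$;
- the links between two tiles $C,C'$ have weight $m(C,C')\le\varepsilon L\min\{\partial C,\partial C'\}$.

In the next lemma, the *size* of a set $X$ has one of two meanings. It is either $\partial X$, or the number of terminals from a fixed set that have an end in $X$.

**Lemma 5.1.** *Let $\mathcal C_0$ be a partition of $V(J)$ into sets of size at most $B$. There is a partition $\mathcal C$ into tiles of size at most $B$ such that $\operatorname{vol}\mathcal C\le(1+\varepsilon L)\operatorname{vol}\mathcal C_0$ and the following holds.*

*Suppose that the edges between tiles have weight $z\ge\delta\operatorname{vol}\mathcal C$. Mark any family of tiles that includes all those of size greater than $B/2$. Then there are disjoint mosaics of unmarked tiles such that:*

- *in each mosaic, the sizes of the tiles sum to more than $B$;*
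- *the links of the mosaics, together with the edges between a marked tile and another tile, have weight at least $z/4$.*

*Proof.* Put $\psi(x):=x(1+\varepsilon\log x)$ and $\psi(0):=0$. On the relevant integers, $1\le\psi(x+1)-\psi(x)\le2$. Among partitions into sets of size at most $B$, choose $\mathcal C$ to minimise $\sum_C\psi(\partial C)$. Comparison with $\mathcal C_0$ gives the volume bound.

Suppose that a part has a cut of weight $e<\varepsilon a/4$ that divides its boundary into weights $a\le a'$. Both sides have size at most $B$, and
$$\psi(a+e)+\psi(a'+e)\le\psi(a)+\psi(a')+4e<\psi(a)+\psi(a')+\varepsilon a\le\psi(a+a').$$
This contradicts minimality, so all parts are tiles.

Next consider tiles $C_i$ with nonempty boundaries whose sizes sum to at most $B$. Let $m$ be the weight of the edges between them, and put $\Sigma:=\sum\partial C_i$. We are allowed to merge these tiles, and $\psi(\Sigma-2m)\le\psi(\Sigma)-2m$. Hence
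$$2m\le\varepsilon\sum_i\partial C_i\log\frac{\Sigma}{\partial C_i}\le\varepsilon L\Sigma. \tag{1}$$
For two tiles with boundary weights $a\le a'$, the middle expression is at most $\varepsilon a(\log\Sigma+2)\le\varepsilon La$. So any two unmarked tiles satisfy the third condition for a mosaic.

We may assume that the edges between unmarked tiles have weight at least $3z/4$, since otherwise no mosaics are needed. Keep a bipartite subgraph of weight at least $3z/8$ on these tiles. Repeatedly delete a tile of degree less than $\delta\,\partial C/32$, or a cut of conductance less than $1/(64L)$ in a component. The first operation loses weight at most $z/32$ in total, and by Lemma 4.5 so does the second.

Finally, discard the components whose sizes sum to at most $B$. By (1), this loses at most $\varepsilon L\operatorname{vol}\mathcal C/2\le z/32$. The remaining components are mosaics of total weight at least $9z/32$. ∎

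**Lemma 5.2.** *Let $2\le t\le2^L$ and $\varepsilon\le\delta/(tL^6)$. Colour the tiles of a mosaic independently and uniformly with $t$ colours, and let $U_i$ be the union of the tiles of colour $i$. With probability at least $1-2^{-L}$, the following hold for every $i$.*

1. *The links from each tile $C$ to tiles of colour $i$ have weight between $d_C/(2t)$ and $2d_C/t$.*
2. *The boundary of $U_i$ is $\varepsilon\delta/(tL^3)$-linked in $J[U_i]$.*

*Proof.* We have $m(C,C')\le\xi\min\{d_C,d_{C'}\}$, where $\xi:=32/(tL^5)$. By Chernoff's bound, part 1 fails with probability $e^{-\Omega(L^5)}$.

For a function $y$ on the tiles, put $\mathcal E(y):=\sum_{\{C,C'\}}m(C,C')(y_C-y_{C'})^2$. Say that the graph has *gap* $\lambda$, where $\lambda\le1$, if $\mathcal E(y)\ge\lambda\min_a\sum d_C(y_C-a)^2$ for all $y$. By Cheeger's inequality, the mosaic has gap $\lambda=\Omega(L^{-2})$.

Let $A,A'$ be the sides of the bipartition. We first retain only the tiles of colour $i$ in $A$, and all of $A'$. For $C\in A$, define a quadratic form on $\mathbb R^{A'}$ by
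$$Q_C(y):=\min_a\sum_{C'\in A'}m(C,C')(y_{C'}-a)^2.$$
Use the norm $\|y\|^2=\sum_{C'\in A'}d_{C'}y_{C'}^2$. Then $Q_C(y)\le\xi\|y\|^2$. Also $\sum_CQ_C(y)\ge\lambda\|y\|^2$ when $y$ is orthogonal to the constants. By the matrix Chernoff bound, the retained forms sum to at least $\frac{\lambda}{2t}\|y\|^2$ on this subspace, except with probability $e^{-\Omega(L^3)}$.

Write $d'$ and $\mathcal E'$ for the degrees and energy in the retained graph. By part 1, for each function $y$ on this graph there is an $a$ with
$$\sum_{C'\in A'}d'_{C'}(y_{C'}-a)^2\le4\mathcal E'(y)/\lambda.$$
The corresponding sum over the retained part of $A$ is at most $2\mathcal E'(y)$ plus twice the left side. The retained graph therefore has gap $\lambda/14$.

The degrees of the retained tiles in $A$ are unchanged, so we can repeat the argument with the sides exchanged. Thus the graph on the tiles of colour $i$ has gap $\lambda/196$, and hence conductance $\Omega(L^{-2})$. A union bound covers all colours.

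Now put supplies on the boundary of $U_i$, bounded by the weights and summing to zero. The net supply at a tile $C$ is at most $\partial C$ in absolute value. This is at most $64t/\delta$ times the degree of $C$ within colour $i$. The net supplies can therefore be routed along links with congestion $O(tL^2/\delta)$. Completing the flow inside each tile costs a further factor $4/\varepsilon$. Lemma 4.1(1) now gives part 2. ∎

## 6. From the main technical theorem to the main theorem

*Proof of Theorem 1.1.* It suffices to show that a graph of sufficiently large treewidth $t$ has $\lfloor t/(r\log^{O(1)}t)\rfloor$ disjoint subgraphs of treewidth at least $r$. Such subgraphs lift from minors. By Theorems 4.3 and 4.2, we may therefore work in a subcubic graph $G$ with at most $n=\Theta(t^4)$ vertices and a $1$-linked set of $t'\ge t/L^{O(1)}$ dangling terminals, at distinct vertices.

Let $N$ be the order required by Theorem 3.1. Put
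$$\delta:=1/4,\qquad\varepsilon:=\delta/(NL^6),\qquad\beta:=\varepsilon\delta/(NL^3).$$
Let $B$ be $r$ times a sufficiently large fixed power of $L$. We may assume $t'\ge2B$.

Apply Lemma 5.1 with unit weights, with size $\partial X$, and with $\mathcal C_0$ the partition into single vertices. Each tile has at most $t'/2$ terminals, so it sends at least as many edges to other tiles as it has terminals. Hence $2z\ge t'$ and $\operatorname{vol}\mathcal C=2z+t'\le4z$.

Mark the tiles with $\partial C>B/2$. By Lemma 4.1(3), each has treewidth at least $\varepsilon B/288-1\ge r$. If they meet at least $z/8$ edges between tiles, there are at least $t'/(16B)$ of them, and we are done. Otherwise the mosaics have at least $t'/16$ links in total.

Consider one mosaic, with $x$ links. The degree condition gives $x\ge B/256$. We show that it contains a clique-of-sets of order $N$ and width $W:=\lfloor\beta x/(10N^3)\rfloor$.

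Choose an $N$-colouring as in Lemma 5.2. By part 1 of that lemma, every colour class has volume at least $x/N$, and every two classes are joined by at least $x/(2N^2)$ links. The set $T_i$ of links leaving $U_i$ is $\beta$-linked in $G[U_i]$. We select $1$-linked subsets by the uncrossing argument familiar from tangles [24].

Call $S\subseteq U_i$ *small* if $T_i(S)\le|T_i|/2$, and let $e(S)$ count the edges between $S$ and $U_i\setminus S$. Call $X\subseteq T_i$ *free* if $e(S)\ge X(S)$ for every small $S$. Free sets are $1$-linked.

Let $X$ be free with $|X|\le NW$, and call a small set *tight* if $e(S)=X(S)$. A tight set satisfies
$$T_i(S)\le NW/\beta\le x/(10N^2)\le|T_i|/4.$$
The union of two tight sets is thus small, and it is tight by submodularity. So there is a largest tight set, and any terminal whose end lies outside it can be added to $X$ without destroying freeness.

We can now choose the sets $E_{ij}$ one edge at a time. Among the at least $x/(2N^2)$ links between $U_i$ and $U_j$, at most $3x/(10N^2)$ are already chosen or forbidden by a tight set. This gives the clique-of-sets.

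By Theorem 3.1 and the choice of $B$, the vertices of the mosaic support at least $x/(rL^{O(1)})$ disjoint subgraphs of treewidth at least $r$. Summing over the mosaics completes the proof. ∎

## 7. Mixers

From now on we fix a clique-of-sets of width $W$ in $G$. Let $\Delta$ be the least power of two with $\Delta\ge L^9$, and put
$$\delta_0:=\frac{\gamma}{8qL},\qquad\delta:=\frac{\delta_0}{12},\qquad\varepsilon:=\frac{\delta}{qL^6},\qquad\alpha:=\frac{\varepsilon\delta}{qL^3}.$$

Let $s$ and $w$ be powers of two with $\Delta\le s\le w$. A *mixer* of width $w$ and scale $s$ consists of a linkage of $w$ paths, divided into *groups* of $s$ paths, and a family of disjoint subgraphs called *cells*. The interior of each path lies in one cell, and its two end edges are terminals of that cell. We require one of the following properties.

- **Solid mixer.** There is one cell for each group, and the $2s$ end edges of the group are $\alpha$-linked in that cell.
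- **Porous mixer.** Each cell contains at most $s/\Delta$ of the paths. The cells are divided into *families*, and each group lies in one family. If the cells are randomly coloured with $q$ colours, then with probability at least $1-n^{-5}$ the following holds. For each family and each colour, the end edges at the cells of that family and colour are $\alpha$-linked in the subgraph of $G$ induced by those cells.

**Lemma 7.1.** *Let $S_0,\dots,S_{q+1}$ be distinct nodes, and suppose $w\le\delta_0^3W/(16\Delta)$. There is a mixer of width $w$ and scale $s$ whose paths run from $E_{01}$ to $E_{q,q+1}$ and whose cells have all their vertices in $S_1\cup\dots\cup S_q$.*

*Proof.* Put $B:=4\Delta s/\delta_0^2$, so that $B\le W/3$. By Lemma 4.1(2), there is a linkage of $W$ *red* paths passing through $E_{01},E_{12},\dots,E_{q,q+1}$ in order.

We play the game of Lemma 4.6 on the set of red paths. Suppose that, at round $i$, some partition into parts of at most $B$ paths is crossed by at most $\gamma W$ earlier matching edges. Divide its parts into two classes with at least $W/3$ paths each. Inside $S_i$, link at least $W/3$ edges of $E_{i-1,i}$ from the first class to edges from the second. This defines the next matching. Call the interiors of the new paths *blue*.

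The game stops after fewer than $q$ rounds. The blue paths are vertex-disjoint, and each red path is an end of at most $q$ matching edges.

For a set $\mathcal P$ of red paths, let $J(\mathcal P)$ be the union of their interiors and all blue paths. Its terminals are the end edges of the paths in $\mathcal P$. Let $z(\mathcal P)$ be the least number of edges not on paths of $\mathcal P$ whose deletion leaves at most $B$ paths of $\mathcal P$ in each component. Then
$$|\mathcal P|\ge W-\frac{\gamma W}{2q}\quad\Longrightarrow\quad z(\mathcal P)\ge\frac{\gamma W}2. \tag{2}$$
Otherwise these components, with the omitted paths as singletons, would allow another round of the game.

Let $\mathcal P$ be as in (2), and put $z:=z(\mathcal P)$. We show that either there is a mixer, or we can omit at most $4\delta_0W$ further paths and reduce $z$ to at most $0.9z$. This suffices. Starting from all red paths, $L$ such reductions would omit at most $\gamma W/(2q)$ paths and bring $z$ to zero, contrary to (2).

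Put $D:=\lceil z/(\delta_0W)\rceil\le2z/(\delta_0W)$. Give weight $1$ to the edges of an optimal deletion set, and weight $D$ to all other edges and terminals. Define the size of a vertex set to be the number of first edges of paths in $\mathcal P$ with an end in it. The partition into components after the deletion has volume at most $2z+2DW\le5z/\delta_0$.

Apply Lemma 5.1. The edges between the resulting tiles have weight $z'\le1.01z$. Call a path of $\mathcal P$ *intact* if its interior lies in one tile. At most $z'/D\le1.01\delta_0W$ paths are not intact. If $z'\le z/2$, omitting those paths gives the required reduction.

Otherwise $z'\ge\delta\operatorname{vol}\mathcal C$. Mark the tiles of size at least $2s/\delta_0$, and let $X$ be the union of the marked tiles and the mosaics from Lemma 5.1. There are three cases.

*Case 1: the marked tiles contain at least $\delta_0W$ intact paths.* There are at most $\delta_0W/(2s)$ marked tiles. Those with fewer than $s$ intact paths therefore contain at most $\delta_0W/2$ in total. Hence at least $\delta_0W/(2B)\ge w/s$ tiles contain $s$ intact paths each. They give a solid mixer.

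*Case 2: the mosaics contain at least $\delta_0W$ intact paths.* There are at most $W/B$ mosaics. Discard those with fewer than $\delta_0B/2$ intact paths, losing at most $\delta_0W/2$ paths. In each tile of the remaining mosaics keep $s/\Delta$ intact paths, or all of them if there are fewer. This keeps a proportion at least $\delta_0/(2\Delta)$.

Each remaining mosaic keeps at least $\delta_0^2B/(4\Delta)=s$ paths, so at least half of its kept paths can be arranged into groups. There are at least $\delta_0^2W/(8\Delta)\ge w$ grouped paths. By Lemma 5.2 we obtain a porous mixer, with tiles as cells and mosaics as families.

*Case 3: $X$ contains fewer than $2\delta_0W$ intact paths.* Omit these paths and all paths that are not intact. Cut each blue path at its vertices on the remaining red paths. Delete one edge from each resulting segment that joins remaining red paths in different tiles. Every component now contains remaining red paths from at most one tile.

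If such a segment meets $X$, it contains at least two edges between tiles that have an end in $X$. If it avoids $X$, it contains an edge between tiles with no end in $X$. Edges of the first kind have total weight at least $z'/4$. We have thus deleted at most $7z'/8\le0.9z$ edges, which is the required reduction. ∎

## 8. Choosing the scale

We now fix the remaining parameters. Each of $Q,Y,\Gamma,M,\sigma$ is the least power of two satisfying its inequality:
$$Q\ge\frac{\Delta L^6}{\alpha^3},\qquad p:=\Big(\frac{\alpha}{8Q}\Big)^2,\qquad\theta:=\frac{\alpha^2p}{64},\qquad\mu:=\frac{52p}{\alpha Q},$$
$$Y\ge\frac{5\Delta L^5}{\theta},\qquad\Gamma\ge\frac{q^2L^2}{\alpha\theta},\qquad M\ge\frac{4Y^2q^2\Gamma}{\gamma},\qquad\sigma\ge\frac{64M^2}{p\mu}.$$
These numbers and their reciprocals are moderate, and
$$\theta/\mu\ge\Delta L^6/3328. \tag{3}$$

Put $s_j:=2^j\sigma$, and let $h$ be least with $s_h\ge\sigma^{23}r$. Let $w$ be the largest power of two not exceeding $\delta_0^3W/(16\Delta)$. We may assume $w\ge\sigma s_h$, since otherwise Theorem 3.1 asks for no subgraphs when $c$ is large enough. In particular, $h\le L$. Our goal is to find at least $w/(2\sigma^{24}r)$ disjoint subgraphs of treewidth at least $r$.

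### Ports

A *port* occupies $h(q+1)+1$ nodes. It begins with a *front node* and ends with a *back node*. Between them lie mixers of width $w$ and scales $s_1,\dots,s_h$, in this order, with one node between consecutive mixers. The mixers come from Lemma 7.1. We join their paths inside the intermediate nodes by Lemma 4.1(2). This gives $w$ *strands* from the front node to the back node.

We speak of the *$j$-mixer*, the *$j$-cells*, and the *$j$-groups* of a port. The $j$-groups partition the strands. Partitions for different values of $j$ need not be related. Different ports use different nodes.

Suppose that a mixer of scale $s_j\ge\sigma r$ is solid. Its $w/s_j\ge w/s_h$ cells have treewidth at least $r$ by Lemma 4.1(3), and our goal is reached. We may thus assume that
$$\text{every solid mixer has scale less than }\sigma r. \tag{4}$$

Two ports form a *$j$-noisy pair* if both $j$-mixers are solid and there is a linkage of $w/M$ paths with these properties:

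- it joins back end edges of one $j$-mixer to back end edges of the other;
- its internal vertices lie in nodes of the two ports behind their $j$-mixers;
- fewer than $2^j$ of its paths join any given pair of $j$-cells.

### Blocks

Build $2LY+2ML^2Y$ ports. This needs a moderate number of nodes, which determines the order required in Theorem 3.1.

For $j=1,\dots,h$ in turn, reserve disjoint $j$-noisy pairs among the ports not yet reserved. Stop when $MLY$ pairs have been reserved for $j$, or when none is left. In the first case call $j$ *abundant*. If $j$ is not abundant, no two unreserved ports form a $j$-noisy pair.

Arrange $2LY$ unreserved ports into $LY$ pairs, called *blocks*. For each abundant $j$, give each block its own $M$ reserved $j$-noisy pairs. The *core* of a block consists of its two front nodes and all ports given to it. A *core linkage* joins front end edges of the strands of one port of the block to those of the other, with its internal vertices in the core.

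A core linkage is *$j$-scattered* if at most $\mu s_j$ of its paths join any given pair of $j$-groups. A block *covers* $j$ if one of its two $j$-mixers is porous, or if it has a $j$-scattered core linkage of at least $(1+j/L)\theta w$ paths.

**Lemma 8.1.** *Every block covers every abundant index.*

*Proof.* Let $j$ be abundant, put $s:=s_j$, and let $u,u'$ be the ports of the block. We find a $j$-scattered core linkage of at least $2\theta w$ paths.

In each of the block's $M$ noisy pairs for $j$, call one port *left* and the other *right*. Their linkages give $w$ *middle paths* between a total of $2Mw/s$ cells. Repeatedly discard a cell that meets fewer than $s/(8M)$ middle paths, together with those paths. At least $3w/4$ paths remain. Let $d_C$ be the number at a remaining cell $C$.

From each left cell $C$, follow $d_C$ strands to the front node of its port. Using Lemma 4.1(2), continue all these paths to the front node of $u$, and then to distinct front end edges of $u$. Call the resulting paths *connectors*, and *label* each by the $j$-group of $u$ that it reaches. Do the same on the right, with $u'$. Each label occurs at most $s$ times.

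Call $C$ *heavy* if some label occurs on at least $\sqrt p\,d_C$ of its connectors, and *light* otherwise.

*Case 1: at least $w/4$ middle paths have two heavy ends.* Fix such a label at each heavy cell. By Lemma 4.1(2), a proportion at least $\alpha\sqrt p$ of these paths extends through the left cells to connectors with the fixed labels. Doing the same on the right gives a core linkage of at least $\alpha^2pw/4\ge2\theta w$ paths.

Each label was fixed by at most $8M/\sqrt p$ cells. So a pair of labels is joined by at most $(64M^2/p)2^j\le\mu s$ paths.

*Case 2: otherwise.* By symmetry, at least $w/4$ middle paths have a light left end. Extend at least $\alpha w/4$ of them through their right cells and along right connectors. Let $x_C$ count the extended paths at the left cell $C$. Discard the cells with $x_C<\alpha d_C/8$. For the others, $x:=\sum x_C\ge\alpha w/8$.

Keep $x_C$ left connectors at $C$. At most $\sqrt p\,d_C\le x_C/Q$ of them share a label. The choice of $\sigma$ ensures that $px_C\ge1$ and $ps\ge2Q$.

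Make the following independent uniform choices.

- Give each right label one of $Q$ colours.
- At each left cell, pick one extended path, and give the cell the colour of that path's right label.
- At each left cell $C$, select $\lceil px_C\rceil$ of its kept connectors.

With probability at least $1-pQ\ge1/2$, at least $px_C$ extended paths at $C$ have the colour of $C$. When this happens, join at least $\alpha px_C$ of them through $C$ to selected connectors. The resulting core linkage has expected size at least $\alpha px/2$.

A *collision* is an ordered pair of selected connectors, possibly equal, that have the same label and whose cells have the same colour. Two paths with the same pair of labels give a collision. Fix a kept connector $e$. Among the kept connectors with its label, consider those whose cells receive the colour of the cell of $e$. Their expected number is at most $3s/Q$, for the following reasons.

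- At most $s/Q$ of them belong to the cell of $e$.
- Cells that pick a different right label contribute at most $s/Q$ in expectation.
- Suppose that the cell of $e$ picks a right label occurring $y_C$ times at each cell $C$. Other cells that pick this label contribute at most $\sum_C(x_C/Q)(y_C/x_C)\le s/Q$ in expectation.

A connector is selected with probability at most $2p$, and two distinct connectors are both selected with probability at most $4p^2$. The expected number of collisions is therefore at most $(2p+12p^2s/Q)x\le13p^2sx/Q$.

Delete all paths whose pair of labels occurs more than $\mu s$ times. This deletes at most $13p^2x/(Q\mu)=\alpha px/4$ paths in expectation. Some outcome thus leaves a $j$-scattered linkage of at least $\alpha px/4\ge2\theta w$ paths. ∎

For each block, consider the largest index in $\{1,\dots,h\}$ that it does not cover, or $0$ if it covers all of them. By (4), this number is less than $h$. So some $Y$ blocks have the same number, say $b$. We keep only these blocks, and from now on write $s:=s_b$. They have the following properties.

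- They cover every $j$ with $b<j\le h$, and $s\le\sigma r$.
- If $b\ge1$, their $b$-mixers are solid. By Lemma 8.1, $b$ is not abundant, so no two of their ports form a $b$-noisy pair.

Call a core linkage *bundled* if $b=0$, or if it joins at most $w/(\mu s)$ distinct pairs of $b$-groups. In the blocks we have kept,
$$\text{every core linkage becomes bundled after deleting fewer than }(1+b/L)\theta w\text{ paths.} \tag{5}$$
Indeed, for $b\ge1$, delete the paths whose pair of $b$-groups occurs at most $\mu s$ times. They form a $b$-scattered linkage, and $b$ is not covered.

## 9. Proof of Theorem 3.1

We first build a gadget for each scale above $s$. We then put the gadgets in series, obtain $q$ disjoint networks by random colouring, and play the game of Lemma 4.6 in them. Finally, we contract the cells of scale $s$ and apply Theorem 4.4. Put $\eta:=1/(1000L)$.

### Gadgets

A *$j$-gadget* in a block consists of some $j$-cells and a linkage of directed paths whose interiors avoid those cells. The paths are of three kinds. *Entries* run from one back node to a cell, *exits* run from a cell to the other back node, and *inner paths* join two cells. Outside the core these paths follow strands. Inside the core they follow a bundled core linkage. The numbers of entries and exits are equal, and this number is the *width* of the gadget.

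**Claim 9.1.** *For $b<j\le h$, each kept block has a $j$-gadget of width between $\theta w/(\Delta L^4)$ and $w/\Delta$, and a nonnegative matrix $P$ indexed by entries and exits, with the following properties.*

1. *Each cell meets at most $s_j/\Delta$ entries and at most $s_j/\Delta$ exits.*
2. *$P$ has row sums $1$, column sums at most $1+\eta$, and values at most $2/s_j$.*
3. *With probability at least $1-n^{-5}$, a random $q$-colouring of the cells satisfies the following for each colour $i$. Let $0\le X\le2q^2P$ be a matrix supported on entries and exits at cells of colour $i$. Then there is a flow of congestion at most $\Gamma$ whose values on entries and exits are the row and column sums of $X$. Apart from entries and exits, it uses only cells of colour $i$, forward inner paths between them, and edges between such cells in a porous mixer.*

*Proof.* Suppose first that one of the two $j$-mixers is porous. Link all $w$ strands of the two ports through the front nodes, and apply (5). At most $w/4$ paths are deleted. We may thus choose $w/(\Delta s_j)$ groups of the porous mixer, and $s_j/2$ surviving strands in each.

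Use all cells of this mixer. The entries are the portions of the chosen strands behind it. The exits continue from it through the core and along whole strands of the other port. There are no inner paths. Put $P(e,e'):=2/s_j$ when $e,e'$ belong to the same group, and $0$ otherwise. The width is $w/(2\Delta)$. Part 3 follows from porosity and Lemma 4.1(1), since the supplies balance within each family.

Now suppose that both $j$-mixers are solid. Since $j$ is covered, (5) gives a core linkage of $E_0\ge\theta w/L$ paths that is both $j$-scattered and bundled. View it as a bipartite multigraph on the $2w/s_j$ cells. We first make its degrees roughly uniform on each side.

Vertices of degree less than $\theta s_j/(4L)$ meet at most $E_0/2$ edges. Classify the other vertices by degree, in powers of two. We obtain $D_1,D_2\in[\theta s_j/(4L),s_j]$ and at least $E_0/(2L^2)$ edges whose ends on side $i$ have original degree in $(D_i/2,D_i]$. There are at most $2E_0/D_i$ such vertices on side $i$.

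In this subgraph, repeatedly delete a vertex on side $i$ of degree less than $D_i/(16L^2)$. There remain $E\ge E_0/(4L^2)$ edges. Let $d_C$ and $m(C,C')\le\mu s_j$ be the remaining degrees and multiplicities. These edges, extended along strands to their cells, are the inner paths.

Put $D:=\max\{D_1,D_2\}$. Choose $\rho\in[s_j/(4\Delta D),\,s_j/(2\Delta D)]$ so that $\rho E$ is an integer. Round each $\rho d_C$ up or down to an integer $t_C$, so that the sum on each side is $\rho E$. Since $s_j\ge\sigma$, each $\rho d_C$ is at least $3/\eta$, and the relative rounding errors are at most $\eta/3$.

Use the back portions of $t_C$ strands at $C$ as entries on the first side, and as exits on the second. Then $t_C\le s_j/\Delta$, and the width $\rho E$ lies in the required range. For an entry $e$ at $C$ and an exit $e'$ at $C'$, put
$$P(e,e'):=\frac{m(C,C')}{d_C\,t_{C'}}.$$
The row sums are $1$, and the column sums are at most $(1+\eta/3)/(1-\eta/3)\le1+\eta$. By (3),
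$$P(e,e')\le\frac{2\mu s_j}{\rho\,d_Cd_{C'}}\le\frac{2^{11}L^4\mu\Delta}{\min\{D_1,D_2\}}\le\frac{2^{13}L^5\mu\Delta}{\theta s_j}\le\frac2{s_j}.$$

For part 3, divide the flow from $C$ to $C'$ equally among their inner paths. Each carries at most $2q^2t_C/d_C\le4q^2\rho\le8q^2L/\theta$. Completing the flow inside the cells gives congestion at most $8q^2L/(\alpha\theta)\le\Gamma$. ∎

### Putting the gadgets in series

We build two chains, called left and right. Each begins with $w/(4s)$ disjoint *base cells*, each having $s$ exits to the back node of a port.

If $b\ge1$, take $b$-cells of one port, with the back portions of their strands as exits.

If $b=0$, take a rooted tree in the front node of one port that contains the ends of all its strands. Repeatedly remove a minimal subtree, consisting of a vertex and all its descendants, that carries at least $\sigma$ strand ends. Each such subtree carries at most $3\sigma$ ends, so we obtain at least $w/(4\sigma)$ of them. Use $w/(4\sigma)$ of these subtrees as base cells, each with $\sigma$ whole strands as exits. Since they are connected, their terminals are $1/\sigma$-linked.

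The base cells form level $b$. For $j=b+1,\dots,h-1$, form level $j$ of each chain from $j$-gadgets in unused blocks. Add gadgets until their total width first reaches the number of exits of the preceding level. Form one common level $h$ in the same way, wide enough for both chains. By (4), all its gadgets are porous.

Every level has width at most $w/4+Lw/\Delta\le1.01\,w/4$. There are at most $2L$ levels of gadgets, each using at most $\Delta L^4/\theta$ blocks. So at most $Y$ ports of blocks are used, and enough blocks are available.

Join all exits of each level to distinct entries of the next. To do so, decide how many paths should pass between each pair of back nodes, select that many edges between the two nodes, and apply Lemma 4.1(2) inside each back node. The left chain is joined to entries of level $h$, and the right chain to exits of level $h$. Call the resulting paths between cells of consecutive levels *wires*.

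Colour all gadget cells independently with $q$ colours. Give the base end of each wire leaving a base cell its own independent random colour. A wire *has colour $i$* if both its ends do. The *network of colour $i$* consists of these wires, together with the cells, inner paths, and edges allowed for colour $i$ in Claim 9.1(3). The $q$ networks are disjoint outside the base cells.

Let $a$ be a function on the wires between levels $j$ and $j+1$ of one chain, with $0\le a\le2/s_j$ and $\sum a\le2$. Changing one random colour changes the sum of $a$ over the wires of colour $i$ by at most $4/\Delta$. These changes total at most $4$. By bounded differences,
$$\Big|\sum_{e\text{ of colour }i}a(e)-\frac1{q^2}\sum_ea(e)\Big|\le\frac{\eta}{q^2}, \tag{6}$$
except with probability at most $2\exp(-\eta^2\Delta/(8q^4))=e^{-\Omega(L^3)}$.

Fix a colouring for which Claim 9.1(3) holds in all gadgets, the porosity property holds at level $h$, and (6) holds for all colours and all the following functions:

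- each row and each column of each matrix $P$ below level $h$;
- the constant $1/s$ on the wires leaving one base cell;
- the constant $2/s_h$ on the wires arriving at one group of level $h$ from one chain.

Put
$$R:=\frac{\sigma^{22}r}{s},\qquad\omega:=\frac{2s}{q^2\Gamma},\qquad v:=\frac{w}{q^2\Gamma}.$$
Here $\omega$ is an integer, and $v$ is $\omega$ times the total number of base cells.

**Claim 9.2.** *Let $\Pi$ partition the base cells of the two chains into parts of at most $R$ cells. The network of each colour contains a linkage of at least $v/20$ paths, each joining a left and a right base cell in different parts of $\Pi$. At most $\omega$ of these paths end at any base cell. Each path ascends the left chain and descends the right chain without reversing direction on a wire or an inner path.*

*Proof.* Fix a colour $i$. Put one unit of flow on each wire of colour $i$ that leaves a base cell. At a gadget below level $h$, distribute the flow on an entry $e$ among the exits $e'$ whose wires have colour $i$, in proportion to $P(e,e')$.

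By (6), the largest flow on a wire grows at each level by a factor of at most $(1+2\eta)/(1-\eta)$. It therefore stays below $1.01$. The amount passing from $e$ to $e'$ is at most $2q^2P(e,e')$. Decompose the flow into sequences of wires. By Claim 9.1(3), any part of this decomposition can be realised with congestion at most $\Gamma$.

Put $U:=w/(4q^2)$. Each base cell sends $(1\pm\eta)s/q^2$ units, so each chain delivers between $0.99U$ and $1.01U$ to level $h$. Let $f(C,A)$ be the amount from a base cell $C$ that reaches a group $A$ of that level. Let $a_A$ and $a'_A$ be the totals reaching $A$ from the left and from the right.

By (6), both totals are at most $\kappa:=1.02\,s_h/(2q^2)$. The bound on the width of level $h$ gives $\sum_A\kappa\le1.04U$. For a left base cell $C$ and a right base cell $C'$, pair up $f(C,A)f(C',A)/\kappa$ units at $A$. This uses no more flow than is available, and the total paired amount is
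$$\sum_A\frac{a_Aa'_A}{\kappa}\ge\sum_A(a_A+a'_A-\kappa)\ge0.94U.$$
The amount paired within parts of $\Pi$ is at most
$$1.01U\cdot\frac{1.01Rs/q^2}{\kappa}\le1.01U\cdot\frac{2Rs}{s_h}\le0.06U.$$

Assign independent random signs to the parts of $\Pi$. Keep only the pairs with $C$ positive and $C'$ negative. Some assignment keeps at least $U/5$ units. Each group of level $h$ receives equal amounts from the two sides. Porosity lets us join these amounts within colour $i$, with congestion at most $2/\alpha\le\Gamma$.

Reverse the flow in the right chain, and divide the whole flow by $\Gamma$. It now has value at least $v/20$ and congestion at most $1$, and at most $\omega$ units start or end at any base cell. Direct all wires and inner paths from the left base towards the right base. Integrality of maximum flows then gives the required linkage. ∎

Apply Lemma 4.6 to a set of $v$ elements, consisting of $\omega$ copies of each base cell. In round $i$, suppose that some partition as in Claim 9.2 separates the ends of at most $\gamma v$ earlier paths. Add the linkage of colour $i$ given by the claim, and view it as a matching on the copies. The game stops after fewer than $q$ rounds. We obtain a linkage $\mathcal L$ such that
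$$\begin{gathered}\text{every partition of the base cells into parts of at most }R\text{ cells}\\ \text{separates the ends of more than }\gamma v\text{ paths of }\mathcal L.\end{gathered} \tag{7}$$

### Contracting at the chosen scale

We define a multigraph $K$. If $b=0$, its vertices are the base cells and its edges are the paths of $\mathcal L$.

If $b\ge1$, its vertices are all $b$-cells in the ports of blocks that we have used. Apart from its ends, a path of $\mathcal L$ meets such a cell only by crossing it along a strand. Cut the paths at these cells. The resulting *segments* are the edges of $K$.

In both cases the cells are disjoint, and the edges of $K$ represent a linkage whose interior avoids them. The graph $K$ has at most $Yw/s$ vertices, degrees at most $2s$, and multiplicities at most $s$. The designated terminals of each cell are $1/\sigma$-linked in it.

Call an edge of $K$ *thin* if its pair of ends has multiplicity less than $2^b$.

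**Claim 9.3.** *At most $\gamma v/2$ edges of $K$ are thin.*

*Proof.* There are none if $b=0$. Suppose $b\ge1$. Every gadget cell has scale greater than $s$, so it lies behind the $b$-mixer of its port. Each segment is therefore of one of two types.

A segment of the first type joins the two ports of a block through their front nodes, following the bundled core linkage of the gadget. These segments join at most $w/(\mu s)$ pairs of cells in each block. At most $2^bw/(\mu s)=w/(\mu\sigma)\le w/M$ of them are thin.

A segment of the second type joins two ports at consecutive levels, with its interior in the nodes behind their $b$-mixers. The two ports do not form a $b$-noisy pair. So fewer than $w/M$ of the segments between them are thin.

Summing over pairs of ports gives at most $Y^2w/M\le\gamma v/2$ thin edges. ∎

Let $K^*$ be the simple graph obtained by deleting the thin edges and merging parallel edges. It has maximum degree at most $2\sigma$, and at most $Y\sigma w/s$ edges.

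Put $a:=w/(\sigma s)$. Any $2a$ edges of $K^*$ represent at most $2as\le\gamma v/2$ edges of $K$. By (7) and Claim 9.3, deleting at most $2a$ edges from $K^*$ always leaves a component with more than $R$ vertices.

Apply Lemma 4.5 with $\phi:=\sigma^{-4}$. It deletes at most $a$ edges and leaves components of conductance at least $\phi$. The components with more than $R$ vertices must contain more than $a$ edges in total. Hence they contain at least $a/\sigma$ vertices.

Let $t:=\lceil\sigma^3r/s\rceil$. Since $s\le\sigma r$, we have $t\le2\sigma^3r/s$. A bounded-degree expander provides a graph $H$ of treewidth at least $t$ with
$$|V(H)|+|E(H)|=O(t)\le\sigma^4r/s.$$
By Theorem 4.4, a component with $m>R$ vertices contains as a minor every graph with at most $m/\sigma^{18}$ vertices and edges in total. It therefore contains $\lfloor m/R\rfloor\ge m/(2R)$ disjoint $H$-models. Altogether, $K^*$ has at least
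$$\frac{a}{2\sigma R}=\frac{w}{2\sigma^{24}r}$$
disjoint subgraphs of treewidth at least $t$.

Let $K_0$ be one of them. Let $G_0$ be the union of its cells and of the paths represented by its edges. These graphs $G_0$ are pairwise vertex-disjoint, and it remains to bound their treewidth.

By Theorem 4.2, $K_0$ has a $1$-linked set of at least $t/4$ vertices. In each corresponding cell, attach new dangling terminals at the ends of $2^b$ of its designated terminals. Consider supplies in $[-1,1]$ on the new terminals, summing to zero. The net supplies at the cells can be routed in $K_0$ with congestion at most $2^b$.

Each edge of $K_0$ represents at least $2^b$ paths, so every such path needs to carry at most one unit. Completing the flow inside the cells gives congestion at most $2\sigma$. The new terminals are thus $1/(2\sigma)$-linked in $G_0$. By Lemma 4.1(3),
$$\operatorname{tw}(G_0)\ge\frac{2^bt}{288\,\sigma}-1\ge\frac{\sigma r}{288}-1\ge r.$$
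This reaches the goal set in Section 8. Since $\sigma$ and $W/w$ are moderate, Theorem 3.1 follows. ∎

## 10. Proofs of the corollaries

In this section $c_0$ is the constant of Theorem 1.1.

*Proof of Corollary 2.1.* We use the divide-and-conquer argument of [10]. A graph with $\nu_{\mathcal F}=m$, where $1\le m\le k$, has no $m+1$ disjoint subgraphs of treewidth at least $r$. By Theorem 1.1, it has a tree-decomposition with bags of size $O(mr\log^{c_0}(2kr+1))$.

For each edge of the decomposition tree, remove the intersection of its two bags. At most one side then has packing number greater than $m/2$. If there is such a side, orient the edge towards it. Some node has no outgoing edge. Deleting its bag leaves components whose packing numbers are at most $m/2$ and sum to at most $m$.

Recurse on the components with positive packing number. There are at most $1+\log k$ rounds, and each deletes $O(kr\log^{c_0}(2kr+1))$ vertices in total. Since the members of $\mathcal F$ are connected, none survives. ∎

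*Proof of Corollary 2.2.* Let $k_j$ count the numbers $r_i$ in $(2^{j-1},2^j]$. Then $k_j2^j\le2S$, and at most $\lceil\log S\rceil+1$ values of $j$ occur. Use Theorem 1.1 to find that many disjoint subgraphs of treewidth at least $2c_0S\log^{c_0}(2S+1)$. Apply it again in the subgraph assigned to $j$, to find $k_j$ disjoint subgraphs of treewidth at least $2^j$. For the last assertion, take $r_i=g(H_i)$. ∎

*Proof of Corollary 2.3.* We argue as in [3]. Put $t':=\lceil c_0p(k+1)\log^{c_0}(p(k+1)+1)\rceil$. In time $2^{O(t')}|G|^{O(1)}$, Amir's algorithm [1] either finds a tree-decomposition of width $O(t')$ or reports that $\operatorname{tw}(G)\ge t'$. In the first case, compute $\pi(G)$. In the second, $G$ has $k+1$ disjoint subgraphs of treewidth at least $p$, so $\pi(G)>k$. ∎
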